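# Stability of the colored Jones polynomial for all links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis and Lê proved that the colored Jones polynomial of an alternating link is stable to all orders. We prove an all-orders stability theorem for every link and every simple Lie algebra. It establishes the stability conjecture of Garoufalidis and Vuong with one correction: fractional powers of $q^n$ must be allowed. The correction is necessary, since the conjecture as stated fails for the knot $9_{46}$. For $A$-adequate links we prove stability in exactly the sense of Garoufalidis and Lê, with an explicit error term. The main new tool is a monodromy theorem for $q$-hypergeometric multisums.

## 1. Introduction

Let $L$ be a framed oriented link with $\ell$ components, $\mathfrak g$ a complex simple Lie algebra, and $\lambda_1,\dots,\lambda_\ell$ dominant weights. Let $J_n$ be the Reshetikhin–Turaev invariant of $L$ colored by $V_{n\lambda_1},\dots,V_{n\lambda_\ell}$. Short roots have squared length $2$, $v=q^{1/2}$, and $[k]=(v^k-v^{-k})/(v-v^{-1})$. For $\mathfrak g=\mathfrak{sl}_2$ and fundamental $\lambda_i$, this is the usual colored Jones polynomial, equal to $[n+1]$ on the unknot.

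Write $\operatorname{val}f$ for the lowest exponent of $q$ in $f$, and $(q)_k=(q;q)_k$. We have $J_n\ne0$, because $J_n(1)$ is a product of dimensions. By Lê's integrality theorem [Le],
$$\hat J_n:=\pm q^{-\operatorname{val}J_n}J_n\in\mathbb Z[q].$$
We choose the sign so that the constant term is positive.

Following [GL2], $(\hat J_n)$ is *stable* if there are $\Phi_j\in\mathbb Z((q))$ such that, for every $k\geq 0$,
$$\operatorname{val}\Big(\hat J_n-\sum_{j\le k}\Phi_j\,q^{j(n+1)}\Big)-k(n+1)\longrightarrow\infty\qquad(n\to\infty).\tag{1}$$
Following [GV], it is *$c$-stable* if (1) holds for Laurent series $\Phi_j(n,q)$ whose coefficients are integer-valued quasi-polynomials in $n$.

### Previous results

To my knowledge, the best previous results are the following.

* For $\mathfrak{sl}_2$, Garoufalidis and Lê proved stability for alternating links and announced it for positive links [GL2].
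* For $A$-adequate links, Armond [Ar] proved (1) for $k=0$, and Rozansky [Ro] categorified this. The first higher terms were computed for certain pretzel knots in [Wa, Be].
* Garoufalidis and Vuong conjectured $c$-stability for all knots and all $\mathfrak g$ [GV, Conjecture 1.5]. They proved it for torus knots in rank $2$.
* Lee and van der Veen [LV] found knots for which the leading coefficient grows linearly in $n$. So stability can fail even on arithmetic progressions.
* For an arbitrary $q$-holonomic sequence, Garoufalidis [Ga] obtained WKB expansions. He showed that each coefficient of the normalized sequence eventually satisfies a linear recursion with constant coefficients. This leaves the characteristic roots unrestricted.

### New results

**Theorem A (all links, all Lie algebras).** For any $L,\mathfrak g,\lambda_1,\dots,\lambda_\ell$ there are integers $N\ge1$ and $d\ge0$, and Laurent series $\Phi_{r,j}(m,q)$ in $q$ for $0\le r<N$ and $j\ge0$, with the following properties. Their coefficients are integer-valued polynomials in $m$ of degree at most $d$. For every $k\ge1$ there is an integer $C_k$ such that
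$$\hat J_{Nm+r}-\sum_{j<k}\Phi_{r,j}(m,q)\,q^{jm}\ \in\ q^{km-C_k}\,\mathbb Z[[q]]\qquad\text{for all }m\ge0 .$$

In particular, the coefficients of $\hat J_n$ are eventually quasi-polynomials in $n$, with a common period and bounded degree. The Garoufalidis–Vuong conjecture therefore holds as stated for $k=0$. It holds to all orders once $q^{n+1}$ is replaced by $q^{\lfloor n/N\rfloor}$.

**Theorem B (adequate links).** Let $\mathfrak g=\mathfrak{sl}_2$, with all $\lambda_i$ fundamental. Suppose $L$ has an $A$-adequate diagram with $c$ crossings and $s$ all-$A$ circles. Then $(\hat J_n)$ is stable. More precisely, there are $\Phi_j\in\mathbb Z((q))$ such that, for all $n\ge0$ and $l\ge1$,
$$\hat J_n-\sum_{j<l}\Phi_j\,q^{j(n+1)}\ \in\ q^{\,l\,(n+1-s-2c(4l+1))}\,\mathbb Z[[q]].$$

Alternating links are $A$-adequate, so this extends the stability theorem of [GL2]. The error bound in [GL2] has unspecified constants and requires $n$ to be large in terms of $l$.

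**Theorem C (fractional powers are necessary).** For $p\ge2$, let $K_p$ be the pretzel knot $P(3,-3,2p-1)$, with the chirality fixed in §6. For $m\ge2$, its colored Jones polynomial satisfies
$$\hat J_{pm}=\frac1{1-q}\sum_{j\in\mathbb Z}q^{pj^2+(p-2)j}-\epsilon_p\,q^{m+1}+O(q^{m+2}),$$
where $\epsilon_2=2$ and $\epsilon_p=1$ for $p\geq 3$. Consequently $K_p$ is not $c$-stable, and any period $N$ in Theorem A for $K_p$ is divisible by $p$.

Up to mirror image, $K_2$ is $9_{46}$.

The normalization in [GV] omits our sign and divides by the quantum dimension. This does not affect the existence of any of these expansions. The sign is eventually periodic (§4), and the division multiplies $\hat J_n$ by $\prod_{\alpha>0}(1-q^{(\rho,\alpha)})/(1-q^{(n\lambda+\rho,\alpha)})$.

Theorem A is proved in §§2–4. The proofs in §5 and §6 can be read independently.

## 2. A monodromy theorem for multisums

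Fix a root $t=q^{1/D}$ of $q$. Let $\mathcal H$ be the smallest class of functions $\mathbb Z^r\to\mathbb Q(t)$, for all $r$, with the following two properties.

* It contains the constants, $(-1)^n$, and $t^{Q}$ for every integer-valued polynomial $Q$ of degree at most $2$. For $d\ge1$ it contains $(t^d;t^d)_n$ and $1/(t^d;t^d)_n$, both extended by zero to $n<0$.
* It is closed under sums, products and integral affine substitutions. It is closed under summation over one variable, provided each such sum has finitely many nonzero terms.

The product of the two Pochhammer functions is the indicator function of $n\ge0$. So $\mathcal H$ contains the indicator functions of integral linear inequalities and equations. It also contains the Gaussian binomial coefficients with arbitrary integer top entry.

Let $\mathbb K=\bigcup_e\mathbb C((q^{1/e}))$ and
$$\Gamma=\{\zeta q^a:\ \zeta\text{ a root of unity},\ a\in\mathbb Q\}\subset\mathbb K^\times .$$
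Let $W=W_r$ be the $\mathbb K$-algebra generated by $x_i^{\pm1},y_i^{\pm1}$ for $1\le i\le r$, where $y_ix_i=tx_iy_i$ and generators with different indices commute. It acts on functions $\mathbb Z^r\to\mathbb K$ by
$$(x_if)(n)=t^{n_i}f(n),\qquad (y_if)(n)=f(n+e_i).$$
Write its monomials as $X^a$ with $a\in\mathbb Z^{2r}$. Define the symplectic form $\omega$ by $X^uX^a=t^{\omega(u,a)}X^aX^u$.

For $0\ne u\in\mathbb Z^{2r}$, put
$$V_u^k=\operatorname{span}\{X^a:\omega(u,a)\ge k\},$$
$$S_u=\{b(X^u):\ 0\neq b\in\mathbb K[z]\text{ has all its roots in }\Gamma\}.$$
The set $S_u\subset V_u^0$ is commutative, closed under products, and stable under conjugation by monomials.

**Definition.** An element $m$ of a left $W$-module is *quasi-unipotent* if $S_um\cap V^1_um\neq\emptyset$ for every $u\ne0$.

For a linear weight $w$ on exponents, let $\operatorname{in}_wP$ be the sum of the terms of $P$ of least weight. The definition says that, for each $u\neq0$, some $P$ annihilating $m$ has $\operatorname{in}_{\omega(u,\cdot)}P\in S_u$.

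**Theorem D.** Every function in $\mathcal H$ is quasi-unipotent.

The definition is modelled on Bernstein–Sato polynomials and the Kashiwara–Malgrange filtration. The theory of holonomic modules over $W$ is due to Sabbah [Sa]. In one variable, the condition that edge polynomials have their roots in $\Gamma$ is called quasi-unipotent monodromy in [GRW, Definition 2.1].

### 2.1. Elementary operations

Fix $u$ and omit it from the notation. Let $N$ be a module generated by finitely many elements $m_i$, and set $V^kN=\sum_iV^km_i$. For $m\in N$ define
$$\nu(m)=\sup\{k:\ Sm\cap V^kN\ne\emptyset\}\in\mathbb Z\cup\{\infty\}.$$
The properties of $S$ give, for $s\in S$,
$$\nu(m+m')\ge\min(\nu(m),\nu(m')),\quad \nu(sm)=\nu(m),\quad \nu(X^am)\ge\nu(m)+\omega(u,a).\tag{2}$$

**Lemma 2.1.** If $\nu(m_i)=\infty$ for all $i$, then $Sm\cap V^1m\ne\emptyset$ for every $m\in N$.

*Proof.* By (2), $\nu(m)=\infty$. The ring $V^0$ is a skew polynomial ring over a quantum torus, so it is Noetherian. Hence $V^0N\cap Wm$ is finitely generated over $V^0$ and lies in some $V^{-k}m$.

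Multiplying by a monomial of weight $l>k$ gives $V^lN\cap Wm\subset V^1m$. Now choose $s\in S$ with $sm\in V^lN$. ∎

**Lemma 2.2.** Quasi-unipotence is preserved by:

1. module homomorphisms;
2. twisting by automorphisms of $W$ that send monomials to $\Gamma$-multiples of monomials;
3. sums;
4. external products $h(n,n')=f(n)g(n')$.

*Proof.* Part 1 is immediate. So is part 2, since such automorphisms preserve $\omega$.

For part 3, let $f,g$ be quasi-unipotent and take $N=Wf+Wg$. By (2), $\nu(f)\ge\nu(f)+1$, so $\nu(f)=\infty$. Likewise $\nu(g)=\infty$. Apply Lemma 2.1 to $f+g$.

For part 4, write $u=(u_1,u_2)$. The operators $X^{u_1}$ and $X^{u_2}$ commute and act on $V_u^0h/V_u^1h$. For each $i$, the class of $h$ is killed by a polynomial in $X^{u_i}$ with roots in $\Gamma$; take $z-1$ if $u_i=0$. So this class generates a finite-dimensional space on which both operators have eigenvalues in $\Gamma$. The same is then true of their product $X^u$. ∎

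### 2.2. Summation

Write $x=x_r$, $y=y_r$ and $W'=W_{r-1}$.

**Proposition 2.3.** If $m$ is quasi-unipotent over $W$, then its class in $N=Wm/(y-1)Wm$ is quasi-unipotent over $W'$.

*Proof.* Fix $0\ne u\in\mathbb Z^{2r-2}$ and put $E=X^u\in W'$. In this proof $X^a$ denotes a monomial of $W'$. Let $m_j\in N$ be the class of $x^jm$. The $m_j$ generate $N$ over $W'$, and
$$\text{the class of }\ x^j\cdot X^ay^lx^im\ \text{ is }\ t^{-jl}X^am_{j+i}.\tag{3}$$

**Step 1: a linear bound.** Apply quasi-unipotence to the monomials $y$ and $y^{-1}$. This gives nonzero Laurent polynomials $b_\pm$, an integer $R$, and elements $P_i\in W'[y^{\pm1}]$ with
$$b_\pm(y)m=\sum_{1\le\pm i\le R}P_i(y)x^im .$$
By (3),
$$b_\pm(t^{-j})m_j=\sum_{1\le \pm i\le R}P_i(t^{-j})m_{j+i}.$$
Choose $j_0\ge R$ such that $b_\pm(t^{-j})\ne0$ for $|j|>j_0$. For such $j$, one of the two relations expresses $m_j$ through elements $m_{j'}$ with $|j'|<|j|$. It uses only a fixed finite set of monomials of $W'$.

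Thus the $m_j$ with $|j|\le j_0$ generate $N$. Use these generators and $u$ to define $\nu$, and put $\varphi(j)=\nu(m_j)$. Induction gives a constant $C$ with
$$\varphi(j)\ge-C|j|.\tag{4}$$
By Lemma 2.1, it suffices to show that $\varphi\equiv\infty$.

**Step 2: a relation for each real slope.** For $\tau\in\mathbb R$, give $X^ay^lx^i$ the weight $\omega(u,a)+\tau i$, and write $\operatorname{in}_\tau$ for the corresponding initial form. We claim that some $P$ annihilating $m$ satisfies
$$\operatorname{in}_\tau P=b(E^dy^e),\tag{5}$$
where $d\ge1$, $e\in\mathbb Z$, and $b\ne0$ has its roots in $\Gamma$. For rational $\tau=e/d$ this is the hypothesis on $m$.

For irrational $\tau$ we use the standard homogenization argument for Gröbner fans. Let $B$ be the algebra generated by the $x_i$ and $y_i$, without inverses, and by a central variable $h$ of weight $0$. It is Noetherian and graded by total degree. Let $I\subset B$ be the graded left ideal spanned by the homogeneous elements that annihilate $m$ when $h=1$.

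Let $\operatorname{in}_\tau I$ be the span of the initial forms of the homogeneous elements of $I$. It is a graded left ideal. In each degree it is the associated graded space of a filtration of $I$, so it has the same dimension as $I$. Choose finitely many initial forms $\operatorname{in}_\tau Q_k$ that generate it.

Since $\tau$ is irrational, monomials of equal weight have equal pairs $(\omega(u,a),i)$. Hence $\operatorname{in}_\sigma Q_k=\operatorname{in}_\tau Q_k$ for all $k$ when $\sigma$ is close to $\tau$. Fix such a rational $\sigma$. Then $\operatorname{in}_\tau I\subset\operatorname{in}_\sigma I$, and equality follows by comparing dimensions.

Take a relation (5) for $\sigma$, multiply it on the left by a monomial $Y$ that clears negative exponents, and homogenize. This shows that a homogenization of $Y\,b(E^dy^e)$ lies in $\operatorname{in}_\sigma I=\operatorname{in}_\tau I$. It is homogeneous for the $\tau$-weight, because $E$ and $y$ have weight $0$. It is therefore the $\tau$-initial form of an element of $I$. Setting $h=1$ and multiplying by $Y^{-1}$ proves (5).

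Now apply (3) to $Pm=0$. The element $b(t^{-ej}E^d)$ lies in $S_u$ for every $j$. So (2) gives a finite set $T_\tau\subset\mathbb Z^2$, independent of $j$, such that
$$\varphi(j)\ge\min_{(\alpha,i)\in T_\tau}\big(\alpha+\varphi(j+i)\big)\quad\text{for all } j,\qquad \alpha+\tau i>0\ \text{ on }T_\tau.\tag{6}$$
An empty minimum is $\infty$.

**Step 3: a minimum principle.** Suppose that $\varphi$ takes a finite value. For $0<\delta\le1$, (4) shows that $\varphi(j)+\delta j^2$ attains a finite minimum at some $j_\delta$. Moreover, $\delta j_\delta^2-C|j_\delta|$ is bounded above independently of $\delta$. Hence $\tau_\delta=-2\delta j_\delta$ is bounded. Choose a sequence $\delta\to0$ along which $\tau_\delta$ converges, say to $\tau$.

Minimality gives
$$\varphi(j_\delta+i)\ge\varphi(j_\delta)+\tau_\delta i-\delta i^2 .$$
Substituting this in (6) yields
$$0\ge\min_{(\alpha,i)\in T_\tau}(\alpha+\tau_\delta i-\delta i^2).$$
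The right side is positive for small $\delta$ in our sequence, a contradiction. ∎

### 2.3. Proof of Theorem D

Summation over $n_r$ is $W'$-linear on functions of finite support in $n_r$, and it kills the image of $y-1$. By Proposition 2.3 it preserves quasi-unipotence.

Restriction to $n_r=0$ is $W'$-linear and kills the image of $x-1$. It is covered by the same proposition, after applying the automorphism $x\mapsto y^{-1}$, $y\mapsto x$.

Lemma 2.2(2) covers invertible affine changes of variables, and multiplication by $(-1)^{n_i}$ or by $t^Q$.

Put $z=t^dx^d$. The three functions $1$, $1/(t^d;t^d)_n$ and $(t^d;t^d)_n$ on $\mathbb Z$ are annihilated, respectively, by
$$y-1,\qquad(1-z)y-1,\qquad(1-z)(y-1+z).$$
Every initial form of each factor, for a nonzero weight, is a monomial or a binomial with coefficients in $\Gamma$. Write $u=eu_0$ with $u_0$ primitive and $e>0$. The $\omega(u,\cdot)$-initial form of each operator is then a monomial times $\prod(X^{u_0}-\gamma)$, with all $\gamma\in\Gamma$. A suitable left multiple of the operator has initial form $\prod(X^u-\gamma^e)\in S_u$. So these three functions are quasi-unipotent.

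Sums are covered by Lemma 2.2(3). A product is an external product restricted to the diagonal. Finally, $f(An+b)$ is obtained from $f(k)\cdot1(n)$ by the invertible substitution $k\mapsto k+An+b$, followed by restriction to $k=0$. ∎

## 3. Quantum link invariants belong to $\mathcal H$

Take $D$ to be twice the determinant of the Cartan matrix.

**Proposition 3.1.** The function $(\lambda_1,\dots,\lambda_\ell)\mapsto J_L^{\mathfrak g}(V_{\lambda_1},\dots,V_{\lambda_\ell})$, extended by zero to non-dominant weights, belongs to $\mathcal H$.

For $\mathfrak{sl}_2$ this is visible in the $R$-matrix state sum. In general we use Verma modules and PBW bases, as in [GL1]. We avoid the PBW structure constants, and so can include $G_2$, which is excluded there.

*Proof.* Work in $U_v(\mathfrak g)$. Put $v_i=v^{(\alpha_i,\alpha_i)/2}$, and let divided powers with negative exponent be zero.

A *word* is a map $Y(k)=Y_1(k_1)\cdots Y_s(k_s)$, where each $Y_j$ is one of the maps $k\mapsto E_i^{(k)}$, $F_i^{(k)}$, $K_i^k$. Call a family of elements *good* if it has the form
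$$\xi(n)=\sum_kc(n,k)Y(k),$$
where $Y$ is a word and $c\in\mathcal H$ has finite support in $k$ for each $n$. Products of good families are good.

**Root vectors.** By [Lu, 37.1.3], Lusztig's automorphism $T'_{i,e}$ satisfies
$$T'_{i,e}(E_i^{(k)})=(-1)^kv_i^{ek(k-1)}K_i^{ek}F_i^{(k)},$$
$$T'_{i,e}(E_j^{(k)})=\sum_{a+b=-ka_{ij}}(-1)^av_i^{ea}E_i^{(a)}E_j^{(k)}E_i^{(b)}\qquad(j\ne i).$$
Formulas of the same shape hold for the $F_j^{(k)}$ and for $T''_{i,e}$. These automorphisms therefore preserve good families. In particular, divided powers of root vectors, and PBW monomials, form good families.

**Verma modules.** Let $M_\lambda=U^-m_\lambda$ be the Verma module of an integral weight $\lambda$. If $\xi$ is good, then
$$\xi(n)m_\lambda=\sum_kc(n,\lambda,k)F(k)m_\lambda ,\tag{7}$$
where $F$ is a word in the $F_i$ alone and $c\in\mathcal H$ has finite support in $k$.

To see this, apply the letters one at a time. A power of $K_i$ contributes a quadratic power of $t$. A letter $E_i^{(a)}$ commutes with $F_j$ for $j\ne i$, and kills $m_\lambda$ unless $a=0$. On a vector $\eta$ of weight $\mu$ it satisfies
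$$E_i^{(a)}F_i^{(b)}\eta=\sum_{0\le h\le a,b}\begin{bmatrix}a-b+\langle\mu,\alpha_i^\vee\rangle\\ h\end{bmatrix}_{v_i}F_i^{(b-h)}E_i^{(a-h)}\eta .$$
The number of such moves depends only on the length of the word. This proves (7).

**Traces.** Lusztig's bilinear form on $U^-$ makes multiplication adjoint to the twisted coproduct [Lu, §§1.2, 1.4]. This coproduct is multiplicative and sends $F_i^{(k)}$ to $\sum_{a+b=k}v_i^{ab}F_i^{(a)}\otimes F_i^{(b)}$. Also,
$$(F_i^{(k)},F_i^{(k)})=1/(v_i^{-2};v_i^{-2})_k .$$
Consequently the pairing of two words in the $F_i$ is a sum over nonnegative integer matrices with prescribed row and column sums. Only entries that match equal letters can be nonzero. Each summand is a quadratic power of $v$ times a product of the norms just displayed. So this pairing lies in $\mathcal H$.

The PBW basis $(b_k)$ is orthogonal, and $(b_k,b_k)$ is a product of such norms [Lu, 38.2.3]. Let $\pi_\mu$ be the projection to weight $\mu$. Identifying $M_\lambda$ with $U^-$, we deduce from (7) that
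$$\operatorname{tr}_{M_\lambda}(\pi_\mu\xi(n)\pi_\mu)=\sum_{k:\ \lambda+\operatorname{wt}b_k=\mu}\frac{(\xi(n)b_km_\lambda,\ b_k)}{(b_k,b_k)}$$
lies in $\mathcal H$ as a function of $(n,\lambda,\mu)$.

This trace is additive in short exact sequences. For dominant $\lambda$, Weyl's formula gives
$$[V_\lambda]=\sum_w\operatorname{sgn}(w)[M_{w(\lambda+\rho)-\rho}]$$
in the Grothendieck group of category $\mathcal O$. Hence $\operatorname{tr}_{V_\lambda}(\pi_\mu\xi(n)\pi_\mu)$, extended by zero, also lies in $\mathcal H$.

**Links.** The operators $R^{\pm1}$ are ordered products of a diagonal operator $v^{\pm(\mu,\mu')}$ and one factor for each positive root $\beta$ [Ja, 8.30]. Up to the order of the tensor factors, this factor has the form
$$\sum_{k\ge0}(\pm1)^kv^{Q(k)}\,(v^{(\beta,\beta)};v^{(\beta,\beta)})_k\ F_\beta^{(k)}\otimes E_\beta^{(k)},$$
with $Q$ integer-valued and quadratic.

Present $L$ as a closed braid and expand every crossing. Fix all summation indices $k$, and a weight $\mu_j$ at one point of the $j$-th component. All other weights are then linear in $(k,\mu)$. The diagonal operators, the pivotal elements and the framing correction contribute a quadratic power of $t$. Therefore
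$$J_L^{\mathfrak g}=\sum_{k,\mu}c(k,\mu,\lambda)\prod_{j=1}^\ell\operatorname{tr}_{V_{\lambda_j}}\big(\pi_{\mu_j}\xi_j(k)\pi_{\mu_j}\big).$$
Here $c\in\mathcal H$, and $\xi_j$ is the good family obtained by multiplying the divided powers along the $j$-th component. For fixed colors only finitely many terms are nonzero. ∎

## 4. Proof of Theorem A

We use the following result [Ga, Theorem 1.1(a)].

> If nonzero $f_n\in\mathbb Q(t)$ satisfy a nontrivial linear recursion with coefficients in $\mathbb Q[t^n,t]$, then the order of $f_n$ at $t=0$ is a quadratic quasi-polynomial in $n$ for large $n$.

Extend $J_n$ by zero to $n<0$. By Proposition 3.1 and Theorem D, it is annihilated by a nonzero element of $W_1$. Applying a suitable $\mathbb Q(t)$-linear map $\mathbb K\to\mathbb Q(t)$ to the coefficients gives a nontrivial recursion over $\mathbb Q(t)$.

So there is an $N_0$ with the following property. For each residue $r_0$ there is an integer-valued polynomial $Q$ of degree at most $2$ such that
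$$g(m):=t^{-Q(m)}J_{N_0m+r_0}=\pm\hat J_{N_0m+r_0}\qquad(m\gg0).$$
The function $g$ lies in $\mathcal H$. Theorem D, with $X^u=y$, gives
$$b(y)\,g=xPg,\tag{8}$$
where $b$ is monic with roots in $\Gamma$, and $P$ involves no negative power of $x$.

Choose $e$ so that the complete field $\mathbb K_0=\mathbb C((q^{1/e}))$ contains $t$, the coefficients of $P$ and the roots of $b$. Require also that $\gamma^e\in q^{\mathbb Z}$ for each root $\gamma$. One $e$ serves for all $r_0$.

We work with germs at $m=+\infty$ of sequences in $\mathbb K_0$. Put
$$O_\beta=\{h:\ \operatorname{val}h(m)\ge\beta m-O(1)\}.$$
For $\gamma\in\mathbb K_0^\times$, the operator $y-\gamma$ maps $O_\beta$ onto itself. A preimage of $h$ is
$$\sum_{0\le i<m}\gamma^{m-1-i}h(i)\quad\text{if }\operatorname{val}\gamma\ge\beta,\qquad-\sum_{i\ge0}\gamma^{-i-1}h(m+i)\quad\text{if }\operatorname{val}\gamma<\beta .$$
Hence $b(y)O_\beta=O_\beta$.

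Let $d(\gamma)$ be the number of roots of $b$, with multiplicity, in $\{\gamma,\gamma/t,\gamma/t^2,\dots\}$. Let $\mathcal E$ be the $\mathbb K_0$-span of the sequences $m^i\gamma^m$ with $0\le i<d(\gamma)$. It is stable under $x$ and $y^{\pm1}$, and it contains $\ker b(y)$.

On sequences $p(m)\gamma^m$ with $p$ a polynomial, $b(y)$ lowers the degree of $p$ by exactly the multiplicity of the root $\gamma$. That multiplicity is $d(\gamma)-d(\gamma/t)$. It follows that $x\mathcal E\subset b(y)\mathcal E$.

We know that $g\in O_0$. If $g\in\mathcal E+O_\beta$, then (8) gives
$$b(y)g\in x\mathcal E+O_{\beta+1/D}\subset b(y)(\mathcal E+O_{\beta+1/D}),$$
and so $g\in\mathcal E+O_{\beta+1/D}$. Thus $g\in\mathcal E+O_\beta$ for every $\beta$.

Every $\gamma$ with $d(\gamma)>0$ satisfies $\gamma^e\in q^{\mathbb Z}$. For $0\le r_1<e$ and every $k$, we therefore obtain a finite expansion
$$g(em+r_1)\in\sum_{j<k}\Phi_j(m)q^{jm}+O_k,\qquad\Phi_j\in\mathbb K_0[m],\quad\deg\Phi_j<\deg b .$$
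For nonzero $\Phi\in\mathbb K_0[m]$, the number $\operatorname{val}\Phi(m)$ is eventually constant. So the $\Phi_j$ do not depend on $k$, and they vanish for $j<0$.

The coefficient of any fixed $q^a$ in $\Phi_j(m)$ agrees, for large $m$, with its coefficient in
$$q^{-jm}\Big(g(em+r_1)-\sum_{i<j}\Phi_i(m)q^{im}\Big).$$
By induction on $j$, this expression lies in $\mathbb Z((q))$. A polynomial that is integral at all large integers is integer-valued. So $\Phi_j$ involves only integral powers of $q$, and its coefficients are integer-valued.

Finally, the $q^0$-coefficient of $\Phi_0$ is a nonzero polynomial. The sign relating $g$ to $\hat J$ is therefore eventually constant on each progression, and we absorb it into the $\Phi_j$. Take $N=N_0e$, and enlarge $C_k$ to cover the finitely many small values of $m$. ∎

## 5. Proof of Theorem B

We use the Kauffman bracket with $v=A^{-2}$, so that the all-$A$ state governs the lowest degree in $q$. Let $f_n$ be the Jones–Wenzl projector. Put $\Delta_n=(-1)^n[n+1]$ and $\{a\}=v^a-v^{-a}$. The standard skein identities used below can be found in [KL, Li].

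Let $B_n$ be the bracket of the diagram with every component colored by $f_n$. For an $A$-adequate diagram, the top term of $B_n$ in $A$ is $(-1)^{ns}A^{cn^2+2ns}$. This follows from [Li, Chapter 5], because cables of $A$-adequate diagrams are $A$-adequate. Thus
$$\hat J_n=(-v)^{ns}A^{-cn^2}B_n .$$

Yamada's formula (see [Ha, §3] or [Yu, Proposition 3.1]) expands a crossing of two $n$-colored strands as
$$A^{n^2}\sum_{k=0}^nq^{k^2/2}\binom nk_qY_k,\qquad\binom nk_q=\frac{(q)_n}{(q)_k(q)_{n-k}}.$$
Here $Y_k$ joins the four projectors without crossings. It has $n-k$ strands along each arc of the $A$-smoothing and $k$ strands along each arc of the $B$-smoothing.

For $\mathbf k\in\mathbb Z_{\geq0}^c$, put $|\mathbf k|=\sum k_i$ and $\kappa=\max k_i$. For $n\ge\kappa$, let $G_{\mathbf k}(n)$ be the value of the diagram with $Y_{k_i}$ at the $i$-th crossing. Define
$$g_{\mathbf k}(n)=(-v)^{ns}v^{|\mathbf k|}G_{\mathbf k}(n),\qquad e(\mathbf k)=\sum_i\binom{k_i}2 .$$
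Then
$$\hat J_n=\sum_{\mathbf k:\ \kappa\le n}q^{e(\mathbf k)}g_{\mathbf k}(n)\prod_i\binom n{k_i}_q.\tag{9}$$

The next lemma is a form of Armond's degree estimate [Ar].

**Lemma 5.1.** $g_{\mathbf k}(n)\in\mathbb Z[[q]]$.

*Proof.* Consider a closed crossingless diagram with projectors. If replacing the projectors by identities gives $h$ circles, then its value lies in $v^{-h}\mathbb Z[[q]]$. This follows by induction from Wenzl's recursion
$$f_j=f_{j-1}+\frac{[j-1]}{[j]}f_{j-1}e_{j-1}f_{j-1}.$$
Indeed, $[j-1]/[j]\in v\mathbb Z[[q]]$, and inserting $e_{j-1}$ changes $h$ by $\pm1$.

For $\mathbf k=0$ we have $h=ns$. Raising one $k_i$ by $1$ is a single saddle move. So $ns+|\mathbf k|-h$ is even and nonnegative. ∎

**Lemma 5.2.** There is a polynomial $P_{\mathbf k}$ of degree at most $3|\mathbf k|+s$ such that
$$g_{\mathbf k}(n)\prod_i(q^{n+1-k_i};q)_{k_i}^2=P_{\mathbf k}(q^{n+1})\qquad(n\ge\kappa).\tag{10}$$
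Moreover $P_{\mathbf k}(x)\in\mathbb Z[[q]][xq^{-r(\mathbf k)}]$, where $r(\mathbf k)=4|\mathbf k|+s$.

*Proof.* For $k\le n$, put
$$T=(f_n\otimes1_k)(1_{n-k}\otimes U_k)(f_n\otimes1_k),$$
where $U_k$ consists of $k$ nested cups above $k$ nested caps. Place $T$ on one arc of the $A$-smoothing and its reflection on the other. Join their $k$ thin strands above and below. The result is $Y_k$.

The endomorphism $T$ of $V_n\otimes V_1^{\otimes k}$ factors through $V_{n-k}$, which occurs with multiplicity one. The partial trace formula shows that $T$ is $\Delta_n/\Delta_{n-k}$ times the projection to that summand. The other summands are of the types $V_{n-k+2i}$ with $1\le i\le k$.

Let $Z$ be the operator given by a $1$-colored loop around all $n+k$ strands. It acts on $V_j$ by $z_j=-v^{j+1}-v^{-j-1}$. Since $z_{n-k}-z_{n-k+2i}=\{i\}\{n-k+i+1\}$, Lagrange interpolation gives
$$T=(-1)^k\prod_{i=1}^k\frac{Z-z_{n-k+2i}}{\{i\}\{n-k+i\}}.$$

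Substitute this twice at every crossing. It expresses $G_{\mathbf k}(n)\prod_i\prod_{0\le j<k_i}\{n-j\}^2$ as a linear combination of brackets of links that do not depend on $n$. The coefficients are Laurent polynomials in $v^n$ of top degree at most $2|\mathbf k|$.

Each link consists of the $s$ all-$A$ circles, colored $n$, together with $1$-colored components. The all-$A$ circles have zero framing and bound disjoint disks above the projection plane. Only the $Z$-loops meet these disks, once each. So there are at most $2|\mathbf k|$ intersections in total.

If $a$ strands pass through one disk, decompose $V_1^{\otimes a}$ into isotypic parts of types $V_j$ with $j\le a$. This decomposition does not depend on $n$. The surrounding $n$-colored circle acts on $V_j$ by
$$(-1)^n\{(n+1)(j+1)\}/\{j+1\}.$$
So each bracket is $(-1)^{ns}$ times a Laurent polynomial in $v^n$ of top degree at most $2|\mathbf k|+s$.

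Altogether, the left side of (10) equals $R(v^n)$ for some $R\in\mathbb C(A)[X^{\pm1}]$ of top degree at most $6|\mathbf k|+2s$. By Lemma 5.1 these values lie in $\mathbb Z[[q]]$. Hence $R$ has no negative powers of $X$.

The values are also fixed by the automorphism $\sigma:A\mapsto\sqrt{-1}\,A$, which sends $v$ to $-v$. Even $n$ give $R=R^\sigma$, and odd $n$ then give $R(X)=R(-X)$. This proves (10) and the degree bound.

Let $d=3|\mathbf k|+s$. The polynomials
$$(xq^{-\kappa-j};q)_j/(q)_j\qquad(0\le j\le d)$$
form a basis of the polynomials of degree at most $d$. At $x=q^{n+1}$ they take the values $\binom{n-\kappa}j_q$. For $\kappa\le n\le\kappa+d$, these values form a unitriangular matrix over $\mathbb Z[q]$. So $P_{\mathbf k}$ is a $\mathbb Z[[q]]$-linear combination of this basis. The last assertion follows because $\kappa+d\le r(\mathbf k)$. ∎

By Lemma 5.2, the $\mathbf k$-th term of (9) is $q^{e(\mathbf k)}R_{\mathbf k}(q^{n+1})$, where
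$$R_{\mathbf k}(x)=\frac{P_{\mathbf k}(x)}{\prod_i(q)_{k_i}(xq^{-k_i};q)_{k_i}}=\sum_{j\ge0}R_{\mathbf k,j}x^j,\qquad R_{\mathbf k,j}\in q^{-jr(\mathbf k)}\mathbb Z[[q]].$$
Define
$$\Phi_j=\sum_{\mathbf k}q^{e(\mathbf k)}R_{\mathbf k,j}.$$
This converges in $\mathbb Z((q))$, because $e$ grows quadratically and $r$ linearly.

We claim that, for all $n\ge0$ and $l\ge1$,
$$\operatorname{val}\Big(\mathbf 1_{n\ge\kappa}\,R_{\mathbf k}(q^{n+1})-\sum_{j<l}R_{\mathbf k,j}q^{j(n+1)}\Big)\ge l\,(n+1-r(\mathbf k)),\tag{11}$$
where the first term is omitted if $n<\kappa$.

If $n+1>r(\mathbf k)$, then $n\ge\kappa$ and the power series converges to $R_{\mathbf k}(q^{n+1})$. In this case (11) bounds its remainder. If $n+1\le r(\mathbf k)$, the right side of (11) is nonpositive and each term satisfies the bound separately. For the first term this is Lemma 5.1.

Multiply (11) by $q^{e(\mathbf k)}$ and sum over $\mathbf k$. For integers $k$ we have $\binom k2-4lk\ge-2l(4l+1)$. Therefore
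$$e(\mathbf k)-l\,r(\mathbf k)\ge-l\big(s+2c(4l+1)\big).$$
This gives the stated estimate, which implies (1). ∎

## 6. Proof of Theorem C

We use the recoupling formulas of [KL, MV], in the same way as [LV]. Fuse the two strands of the three twist regions into colors $2a,2b,2c$. We choose the chirality so that a half twist in a region with positive parameter acts on color $2j$ by $(-1)^jq^{j(j+1)/2}$, up to a signed monomial depending only on $n$. Up to such a monomial,
$$J_n=\sum_{a,b,c}(-1)^{a+b+c}\,q^{F(a,b,c)}\ \frac{\mathrm{Tet}^2}{\theta(2a,2b,2c)}\prod_{j=a,b,c}\frac{[2j+1]}{\theta(n,n,2j)},\tag{12}$$
where
$$F=\tfrac12\big(3a(a+1)-3b(b+1)+(2p-1)c(c+1)\big).$$
The sum is over $0\le a,b,c\le n$ satisfying the triangle inequalities. The theta and tetrahedron evaluations are
$$\theta(i+j,j+k,k+i)=(-1)^{i+j+k}\frac{[i+j+k+1]!\,[i]!\,[j]!\,[k]!}{[i+j]!\,[j+k]!\,[k+i]!},$$
$$\mathrm{Tet}=\frac{\prod_{i,j}[\beta_j-\alpha_i]!}{[n]!^3\,[2a]!\,[2b]!\,[2c]!}\sum_{z=\max\alpha_i}^{\min\beta_j}\frac{(-1)^z[z+1]!}{\prod_i[z-\alpha_i]!\prod_j[\beta_j-z]!},$$
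with
$$\alpha=(a+b+c,\ n+a,\ n+b,\ n+c),\qquad \beta=(n+a+b,\ n+a+c,\ n+b+c).$$

**Valuations of the terms.** We have $\operatorname{val}[k]!=-k(k-1)/4$. So the valuation of $\theta$ is minus one quarter of the sum of its colors.

In $\mathrm{Tet}$, the ratio of the $z$-th term to the preceding term has valuation $-2-\sum_j(\beta_j-z)<0$. The last term therefore has strictly least valuation. Let $M$ be the largest of $a,b,c$, and let $m_1,m_2$ be the other two. Evaluating at $z=n+m_1+m_2$ gives
$$2\operatorname{val}\mathrm{Tet}=(M-m_1)(M-m_2)-n-m_1-m_2 .$$
Hence a term of (12) has valuation $n/2+E$, where
$$E=F+(M-m_1)(M-m_2)-m_1-m_2 .$$

Now let $n=pm$ with $m\ge2$. Put
$$E_0=-pm^2-2m,\qquad G(j)=pj^2+(p-2)j\ge2j^2 .$$

If $M=a$ or $M=c$, then $E\ge-b\ge-n$. So $E-E_0\ge2m$.

If $M=b$, write $b=n-l$, $c=m+j$ and $a+c=b+h$, with $l,h\ge0$. Substitution gives
$$E-E_0=G(j)+l(2c+1)+h\Big(2(b-c)+\frac{3h+1}2\Big).$$
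All three summands are nonnegative.

* If $l\ge1$, then $E-E_0\ge2|j|+2(m+j)\ge2m$.
* If $l=0$ and $h\ge1$, then $E-E_0\ge2|j|+2((p-1)m-j)\ge2m$.

Since $2m\ge m+2$, only the terms with $b=a+c=n$ matter to the required order.

**The leading terms.** When $b=a+c=n$, the sum in $\mathrm{Tet}$ has one term. Up to a common sign, the summand of (12) is
$$q^F\,\frac{[2n+1]\,[n]!^2\,[2a+1]!\,[2c+1]!}{[a]!\,[c]!\,[n+a+1]!\,[n+c+1]!}=q^{n/2+E_0}\ \frac{q^{G(j)}\,U_j}{1-q}.$$
Here $c=m+j$, $a=(p-1)m-j$, and
$$U_j=\frac{(1-q^{2n+1})\,(q)_n^2\,(q)_{2a+1}\,(q)_{2c+1}}{(q)_a\,(q)_c\,(q)_{n+a+1}\,(q)_{n+c+1}}.$$
We have $(q)_k\equiv(q)_\infty(1+q^{k+1})\pmod{q^{k+2}}$. It follows that
$$U_0=1-\epsilon_pq^{m+1}+O(q^{m+2}),\qquad U_j=1+O(q^{m+1-|j|}).$$
For $j\ne0$ we have $G(j)\ge|j|+1$, so $q^{G(j)}U_j=q^{G(j)}+O(q^{m+2})$. Indices outside the range $-m\le j\le(p-1)m$ have $G(j)\ge m+2$. Summing over $j$ proves the formula in Theorem C.

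**Failure of $c$-stability.** Put $\Theta=(1-q)^{-1}\sum_jq^{G(j)}$. We have shown that
$$\operatorname{val}(\hat J_{pm}-\Theta)=m+1\qquad(m\ge2).\tag{13}$$

Suppose that $K_p$ were $c$-stable. By (1) with $k=0$, each coefficient of $\Phi_0(pm,q)-\Theta$ is a quasi-polynomial in $m$ that vanishes for large $m$. So $\Phi_0(pm,q)=\Theta$. Then (1) with $k=1$ gives $\operatorname{val}(\hat J_{pm}-\Theta)\ge pm-O(1)$, contradicting (13).

Finally, let $N$ be a period as in Theorem A. The same argument gives $\Phi_{0,0}=\Theta$. By (13), some $\Phi_{0,j}$ with $j\ge1$ is nonzero; take the least such $j$. For $n=Npm$, the valuation of $\hat J_n-\Theta$ is both $jpm+O(1)$ and $Nm+1$. Hence $N=jp$. ∎

## References

[Ar] C. Armond, *The head and tail conjecture for alternating knots*, Algebr. Geom. Topol. 13 (2013), 2809–2826.

[Be] P. Beirne, *On the 2-head of the colored Jones polynomial for pretzel knots*, arXiv:1902.07061.

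[Ga] S. Garoufalidis, *The degree of a $q$-holonomic sequence is a quadratic quasi-polynomial*, Electron. J. Combin. 18(2) (2011); arXiv:1005.4580.

[GL1] S. Garoufalidis and T. T. Q. Lê, *The colored Jones function is $q$-holonomic*, Geom. Topol. 9 (2005), 1253–1293.

[GL2] S. Garoufalidis and T. T. Q. Lê, *Nahm sums, stability and the colored Jones polynomial*, Res. Math. Sci. 2 (2015); arXiv:1112.3905.

[GRW] S. Garoufalidis, D. Radchenko and C. Wheeler, *Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles*, arXiv:2611.12257.

[GV] S. Garoufalidis and T. Vuong, *A stability conjecture for the colored Jones polynomial*, arXiv:1310.7143.

[Ha] M. Hajij, *The colored Kauffman skein relation and the head and tail of the colored Jones polynomial*, arXiv:1401.4537.

[Ja] J. C. Jantzen, *Lectures on Quantum Groups*, Amer. Math. Soc., 1996.

[KL] L. Kauffman and S. Lins, *Temperley–Lieb Recoupling Theory and Invariants of 3-Manifolds*, Princeton Univ. Press, 1994.

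[Le] T. T. Q. Lê, *Integrality and symmetry of quantum link invariants*, Duke Math. J. 102 (2000), 273–306.

[Li] W. B. R. Lickorish, *An Introduction to Knot Theory*, Springer, 1997.

[Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[LV] C. R. S. Lee and R. van der Veen, *Colored Jones polynomials without tails*, arXiv:1806.04565.

[MV] G. Masbaum and P. Vogel, *3-valent graphs and the Kauffman bracket*, Pacific J. Math. 164 (1994), 361–381.

[Ro] L. Rozansky, *Khovanov homology of a unicolored B-adequate link has a tail*, Quantum Topol. 5 (2014), 541–579.

[Sa] C. Sabbah, *Systèmes holonomes d'équations aux $q$-différences*, in *D-modules and Microlocal Geometry*, de Gruyter, 1993.

[Wa] K. Walsh, *Higher order stability in the coefficients of the colored Jones polynomial*, arXiv:1603.06957.

[Yu] W. Yuasa, *The $\mathfrak{sl}_3$ colored Jones polynomials for 2-bridge links*, arXiv:1609.07289.
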